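\documentclass[12pt]{amsart}
\usepackage{a4,amsmath,amssymb}

\newtheorem{propo}{Proposition}[section]
\newtheorem{corol}[propo]{Corollary}
\newtheorem{theor}[propo]{Theorem}
\newtheorem{lemma}[propo]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[propo]{Definition}
\theoremstyle{remark}
\newtheorem{remar}[propo]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ot}{\otimes}
\newcommand{\NA}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
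\newcommand{\Wg}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\co}{\mathrm{co}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\iEnd}{\underline{\mathrm{End}}}
\newcommand{\Rel}{\mathrm{Rel}}
\newcommand{\Par}{\mathrm{Par}}
\newcommand{\Sym}{\mathrm{Sym}}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\gr}{gr}

\title[Module categories over pointed Hopf algebras]{Module categories over
pointed Hopf algebras and the Weyl groupoid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the indecomposable exact module categories over $\Rep H$ for every
finite-dimensional complex pointed Hopf algebra $H$ whose group-like elements
commute. Such a category is given by a morphism of the Weyl groupoid, a
Lagrangian subgroup, and a linear form on certain defining relations of the
reflected Nichols algebra, taken up to a finite group. The main step holds for
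all Nichols algebras over finite groups: their Hopf $2$-cocycles are
unobstructed. We deduce this from the weight filtration of perverse sheaves on
configuration spaces. As an application, two Hopf algebras as above are Morita
equivalent if and only if their infinitesimal braidings are related by
reflections and an isometry.
\end{abstract}

\maketitle

\section*{Introduction}

The indecomposable exact module categories over a finite tensor category
\cite{EO} play the role of its quantum subgroups. For the category $\Rep H$ of
finite-dimensional modules over a finite-dimensional Hopf algebra $H$, examples
come from coideal subalgebras, from Drinfeld twists and from Galois objects.
Throughout, the base field is $\CC$.

\medskip

\textbf{1. Module categories over pointed Hopf algebras.}
Let $H$ be a finite-dimensional pointed Hopf algebra with abelian group
$\Gamma$ of group-like elements, and let $V=\CC x_1\oplus\dots\oplus\CC
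x_\theta$ be its infinitesimal braiding. The simple Yetter-Drinfeld modules
over $\Gamma$ are indexed by $\Lambda=\Gamma\times\widehat\Gamma$. This group
carries the quadratic form $\mathbf q(g,\chi)=\chi(g)$, and a subgroup $L$ is
\textit{Lagrangian} if $|L|=|\Gamma|$ and $\mathbf q|_L=1$. Let
$\ZZ^\theta\to\Lambda$, $\beta\mapsto\bar\beta$, be the homomorphism which
sends the standard basis vector $\alpha_i$ to the class of $\CC x_i$. We fix an
embedding $\ZZ^\theta\subset\RR$ with $\alpha_i>0$ for all $i$.

Let $\Wg$ be the finite set of morphisms of the Weyl groupoid with target $V$.
For $w\in\Wg$ let $V_w$ be the source of $w$, with generators in the degrees
$w(\alpha_1),\dots,w(\alpha_\theta)$. For any Nichols algebra
$\NA(X)=T(X)/\cJ$ let
\[ \Rel(X)=\cJ/(X\cJ+\cJ X) \]
be its space of defining relations. Put
\[ \Par(w,L)=\bigoplus_{\beta>0,\ \bar\beta\in L}\big(\Rel(V_w)_\beta\big)^*. \]
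A character $\zeta\in\widehat L$ acts on the summand of degree $\beta$ by
$\zeta(\bar\beta)$. Our main result is Thm.~\ref{th:main}:

\medskip

\noindent{\em The equivalence classes of indecomposable exact module categories
over $\Rep H$ are in bijection with the triples $(w,L,[\eta])$, where
$w\in\Wg$, $L\subset\Lambda$ is a Lagrangian subgroup, and
$[\eta]\in\Par(w,L)/\widehat L$.}

\medskip

No condition is imposed on the order of $\Gamma$ or on the type of the
braiding. The braidings in question are listed in \cite{H2} and their
relations in \cite{A1}, so that the parameter set can be written down in each
case. For $\eta=0$ one finds the graded right coideal subalgebras of $\NA(V)$,
which Heckenberger and Schneider \cite{HS1} put in bijection with $\Wg$. Their
theorem is the starting point of the proof.

Etingof and Ostrik \cite{EO} solved the classification problem for Taft
algebras and supergroup algebras. Andruskiewitsch and Mombelli \cite{AM}
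translated it into the language of comodule algebras. Mombelli developed a
lifting method for these and applied it to $u_q(\mathfrak{sl}_2)$ and to
quantum linear spaces \cite{M1,M2}; see \cite{NSS} for a complete list over
$u_q(\mathfrak{sl}_2)$, \cite{GM} for the groups $\mathbb S_3$ and
$\mathbb S_4$, and \cite{A2} for a survey. Negron \cite{N} described the twists
of small quantum Borel algebras.

The classification also gives an intrinsic meaning to the Weyl groupoid. It is
known that reflections preserve the category of Yetter-Drinfeld modules over
the bosonization \cite{HS2,BLS}. In Thm.~\ref{th:morita} we prove the converse.
Let $H'$ be a second Hopf algebra as above, with data $\Lambda'$ and $V'$.

\medskip

\noindent{\em The categories of Yetter-Drinfeld modules over $H$ and $H'$ are
braided equivalent if and only if, for some $w\in\Wg$, there is an isometry
$\Lambda\to\Lambda'$ which carries $V_w$ to $V'$.}

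\medskip

\textbf{2. Cocycles of Nichols algebras.}
Deformation theory bounds the number of parameters by $\dim\Par(w,L)$. The
difficulty is to show that all values of the parameters occur. We do this in
Thm.~\ref{th:twists} for an arbitrary finite group $\Gamma$ and an arbitrary
finite-dimensional Yetter-Drinfeld module $V$ over it. The Nichols algebra may
be infinite-dimensional, and its relations need not be known. The simplest
case, Cor.~\ref{co:cocycles}, reads as follows.

\medskip

\noindent{\em If $V^\Gamma=0$, then the $\Gamma$-invariant Hopf $2$-cocycles of
$\NA(V)$, up to $\Gamma$-invariant gauge transformations, are in bijection with
the $\Gamma$-invariant linear forms on $\Rel(V)$.}

\medskip

In the lifting strategy of \cite{AAGMV} the corresponding problem is to prove
that certain deformed algebras are non-zero. For finite-dimensional Nichols
algebras of diagonal type this was done by Angiono and Garc\'ia Iglesias
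\cite{AG}, case by case and with computer assistance. We need cocycles with
more general coefficients, one kind for each $L$.

Our argument is uniform. Kapranov and Schechtman \cite{KS1}, building on
\cite{BFS}, identify the quantum shuffle algebra and the Nichols algebra with
direct images and intermediate extensions of local systems. We apply weights to
these sheaves, as Beilinson and Bernstein \cite{BB} did for the Jantzen
filtration, and obtain the algebraic statement of Thm.~\ref{th:key}. The
desired twist is then $(\gamma\ot\gamma)\varDelta(\gamma)^{-1}$, where $\gamma$
solves a differential equation in the shuffle algebra. For quantum Borel
algebras, twists of this form built from Lusztig's divided powers appear in
\cite{N}.

The remaining steps use that $\Gamma$ is abelian. Every module category
degenerates to one given by a graded coideal subalgebra, and this limit is
unique (Sect.~\ref{se:filt}). Reflections turn the coideal subalgebra into a
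whole Nichols algebra (Sect.~\ref{se:refl}), to which Thm.~\ref{th:twists}
applies. We do not classify module categories for non-abelian $\Gamma$.

\section{Shuffle algebras and perverse sheaves}\label{se:shuffle}

Let $\Gamma$ be a finite group and $\cV$ the semisimple braided category of
finite-dimensional Yetter-Drinfeld modules over $\CC\Gamma$. We also admit
$\NN_0$-graded objects with components in $\cV$.

Let $V\in\cV$. Let $T=\bigoplus_nV^{\ot n}$ be the quantum shuffle algebra,
with deconcatenation as coproduct, and let $B=\NA(V)$ be its subalgebra
generated by $V$. A superscript $+$ denotes the part of positive degree. For
$x\in T^+$ put $dx=x\ot1+1\ot x-\varDelta(x)$, and let
\[ P=\{x\in T^+\mid dx\in B\ot B\},\qquad Y=P/B^+. \]
Let $H^2(B)$ be the space of all $a\in B^+\ot B^+$ with
\begin{equation}\label{eq:cocycle}
a\ot1+(\varDelta\ot\id)(a)=1\ot a+(\id\ot\varDelta)(a),
\end{equation}
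modulo $dB^+$. The coalgebra $T$ is cofree. Hence each such $a$ lies in
$dT^+$, and $\ker d=V$. It follows that
\begin{equation}\label{eq:H2}
d:Y\longrightarrow H^2(B)\quad\text{is an isomorphism.}
\end{equation}
Write $\NA(V^*)=T(V^*)/\cJ$. Under the pairing of $T$ with the tensor algebra
$T(V^*)$ we have $B=\cJ^\perp$ and $\CC+P=(V^*\cJ+\cJ V^*)^\perp$. Thus $Y$ is
the graded dual of $\Rel(V^*)$.

Let $\mathrm{Perv}_n$ be the category of perverse sheaves on $\Sym^n(\CC)$
which are constructible for the stratification by multiplicities. Let $j$ be
the inclusion of the open stratum, and $i$ the inclusion of the closed stratum
$Z\simeq\CC$ where all points coincide. The action of the braid group on
$V^{\ot n}$, twisted by the sign, defines a local system $\cL_n$ on the open
stratum. Put
\[ \cI_n=j_{!*}\cL_n[n]\ \subset\ \cT_n=Rj_*\cL_n[n]. \]
We use the correspondence of Kapranov and Schechtman in the following form.

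\begin{theor}\cite{KS1}, see also \cite{KS2}.\label{th:KS}
There are exact functors $\Phi_n$ and $\Phi_{p,q}$ from $\mathrm{Perv}_n$ to
vector spaces, where $p,q\ge1$ and $p+q=n$, and natural transformations
$\mu_{p,q}:\Phi_{p,q}\to\Phi_n$ and $\varDelta_{p,q}:\Phi_n\to\Phi_{p,q}$ with
the following properties.
\begin{enumerate}
\item $\Phi_{p,q}$ factors through the restriction to an open set
$O=\Sym^p(D_1)\times\Sym^q(D_2)$, where $D_1,D_2$ are disjoint discs, and
$\Phi_{p,q}(\cF\boxtimes\cG)=\Phi_p(\cF)\ot\Phi_q(\cG)$ naturally.
\item The common kernel of the $\varDelta_{p,q}$ on $\Phi_n(\cF)$ is
$\Phi_n(\cF_Z)$, where $\cF_Z$ is the largest subobject of $\cF$ supported on
$Z$.
\item On $O$ one has $\cT_n=\cT_p\boxtimes\cT_q$ and
$\cI_n=\cI_p\boxtimes\cI_q$. The inclusion $\Phi_n(\cI_n)\subset\Phi_n(\cT_n)$
is $B_n\subset T_n$, and $\mu_{p,q}$, $\varDelta_{p,q}$ are the components of
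the product and coproduct of $T$.
\end{enumerate}
\end{theor}

Here $\Phi_n(\cF)$ is the stalk at $0$ of the local cohomology sheaf of $\cF$
along $\Sym^n(\RR)$, and the $\varDelta_{p,q}$ are its generalization maps to
the adjacent cells. Their common kernel consists of the germs supported on $Z$,
which is (2).

\begin{theor}\label{th:key}
$P\cap(B^+PB+BPB^+)\subset B$.
\end{theor}

\begin{proof}
A braid permutes the summands $V_{g_1}\ot\dots\ot V_{g_n}$ of $V^{\ot n}$, and
on each of them it is given by a permutation of the factors and an element of
$\Gamma^n$. Hence $\cL_n$ has finite monodromy, and we regard it as a variation
of Hodge structure of weight $0$. By \cite{Sa}, $\cT_n$ has a weight filtration
with semisimple quotients, whose lowest step is $\cI_n$, in weight $n$. This
filtration is local in the classical topology and compatible with external
products. Let $\cM_n\subset\cT_n$ be the step of weight $\le n+1$, and
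$M_n=\Phi_n(\cM_n)$. Then
\[ \cM_n|_O=\cM_p\boxtimes\cI_q+\cI_p\boxtimes\cM_q, \]
and Thm.~\ref{th:KS} gives
\begin{equation}\label{eq:products}
M_pB_q+B_pM_q=\mu_{p,q}\big(\Phi_{p,q}(\cM_n)\big)\subset M_n.
\end{equation}

Let $n\ge2$ and $\cP=(\cT_n/\cI_n)_Z$. By Thm.~\ref{th:KS}(2),(3) we have
$\Phi_n(\cP)=P_n/B_n$. Since $i^!\cT_n=0$,
\[ \cP=i_*\,{}^pH^0i^!(\cT_n/\cI_n)\simeq i_*\,{}^pH^1i^!\cI_n. \]
Let $r:\Sym^n(\CC)\to Z$ be the centre of mass. The dilations about the centre
of mass preserve the strata and contract $\Sym^n(\CC)$ to $Z$. Therefore
$i^!\cI_n\simeq r_!\cI_n$, see \cite[Prop.~3.7.5]{KaS}. The functor $i^!$ does
not lower weights and $r_!$ does not raise them, so this complex is pure of
weight $n$. Hence $\cP$ is pure of weight $n+1$, and
$\cP\subset\cM_n/\cI_n$. In particular $P_n\subset M_n$, which holds trivially
for $n=1$ too.

By semisimplicity, $\cM_n/\cI_n=\cP\oplus\cG$ for some $\cG$. As $Z$ does not
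meet $O$, we have $\Phi_{p,q}(\cP)=0$. Thus, modulo $B_n$, all spaces in
\eqref{eq:products} lie in $\Phi_n(\cG)$, which meets $P_n/B_n$ trivially.
Finally, the degree $n$ part of $B^+PB+BPB^+$ is contained in the sum of the
spaces $M_pB_q+B_pM_q$, again by \eqref{eq:products}.
\end{proof}

\section{Twists of Nichols algebras}\label{se:twists}

We keep the notation of Sect.~\ref{se:shuffle}. A \textit{coefficient functor}
is a linear functor $X\mapsto X^\natural$ from $\cV$ to vector spaces, with a
lax monoidal structure $X^\natural\ot X'^\natural\to(X\ot X')^\natural$,
written $(x,x')\mapsto x\ot x'$, such that the braiding sends $x\ot x'$ to
$x'\ot x$. An example is $X^\natural=X^\Gamma$. We fix such a functor. It is
exact, since $\cV$ is semisimple. For graded $X$ we put
$X^\natural=\prod_nX_n^\natural$, and we write $f$ for $f^\natural$.

If $X$ is an algebra in $\cV$, then $X^\natural$ is an algebra. For the braided
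tensor product of two algebras, the assumption on the braiding means that
\begin{equation}\label{eq:commute}
(x\ot1)(1\ot x')=x\ot x'=(1\ot x')(x\ot1)\quad\text{in }(X\ot X')^\natural.
\end{equation}

\begin{defin}
A \textit{twist} of $B$ is an element $J\in1+(B^+\ot B^+)^\natural$ with
\[ (J\ot1)\,(\varDelta\ot\id)(J)=(1\ot J)\,(\id\ot\varDelta)(J). \]
For $u\in1+(B^+)^\natural$, the twist $J^u=(u\ot u)J\varDelta(u)^{-1}$ is
called \textit{gauge equivalent} to $J$.
\end{defin}

Let $\widetilde T$, $\widetilde B$, $\widetilde P$ be defined like $T$, $B$,
$P$, but for $V\oplus Y$. They contain $T$, $B$, $P$, respectively. We grade
them by letting $Y$ keep its grading, which starts in degree $2$.
Thm.~\ref{th:key} holds for them, since it holds for each $V\oplus Y_{\le n}$.

The subspace $BYB\subset\widetilde B$ is a Hopf bimodule over $B$, with the
coactions given by $\varDelta:BYB\to(BYB\ot B)\oplus(B\ot BYB)$. On the other
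hand, let $W=B+BPB\subset T$. Then $\varDelta(W)\subset W\ot B+B\ot W$, and
reduction modulo $B\ot B$ makes $W/B$ a Hopf bimodule over $B$.

\begin{lemma}\label{le:pi}
The identity of $Y$ extends to a graded morphism $\pi:BYB\to W/B$ of Hopf
bimodules.
\end{lemma}

\begin{proof}
Give $Y$ the trivial coactions. The multiplication maps
$f:B\ot Y\ot B\to W/B$ and $g:B\ot Y\ot B\to BYB$ are morphisms of Hopf
bimodules. Counting letters in $V\oplus Y$ shows that
$\ker g\subset B^+\ot Y\ot B+B\ot Y\ot B^+$. So $f(\ker g)$ is a graded
subbicomodule of $W/B$, and its elements are represented in $B^+PB+BPB^+$.
If it were non-zero, both coactions would be trivial on its component of
lowest degree. A representative of an element of this component would lie in
$P$, and hence in $B$ by Thm.~\ref{th:key}. Thus $f(\ker g)=0$.
\end{proof}

By semisimplicity we can choose a graded morphism $\rho:\widetilde T\to T^+$
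in $\cV$ which maps $BYB$ into $BPB$ and lifts $\pi$. Let $\eta\in Y^\natural$
and let $s$ be an indeterminate. There is a unique $\gamma\in T^\natural[[s]]$
with
\begin{equation}\label{eq:ode}
\gamma(0)=1,\qquad \gamma'=\rho(\gamma\eta\gamma^{-1})\,\gamma,
\end{equation}
where the prime denotes $d/ds$.

\begin{propo}\label{pr:ode}
The series $J=(\gamma\ot\gamma)\varDelta(\gamma)^{-1}$ has coefficients in
$(B\ot B)^\natural$.
\end{propo}

\begin{proof}
Let $\xi=\gamma\eta\gamma^{-1}$ and $z=\rho(\xi)$. The element $\eta$ is
primitive in $\widetilde T$. Hence \eqref{eq:commute} and \eqref{eq:ode} give
\begin{align}
0&=(\xi\ot1+1\ot\xi)J-J\varDelta(\xi),\label{eq:xi}\\
J'&=(z\ot1+1\ot z)J-J\varDelta(z),\label{eq:J}\\
\xi'&=z\xi-\xi z.\label{eq:bracket}
\end{align}
We omit $\natural$ and prove by induction on $n$ that $J\in B\ot B$ and
$\xi\in BYB$ modulo $s^n$. This is clear for $n=1$. Assume it for $n$, and
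compute modulo $s^n$. It suffices to show that $J'\in B\ot B$ and
$\xi'\in\widetilde B$, since $\xi'$ is of degree one in $Y$.

We have $z\in BPB$, with class $\pi(\xi)$ in $W/B$. So the right hand side of
\eqref{eq:J} lies in $W\ot B+B\ot W$. By Lemma~\ref{le:pi}, its class modulo
$B\ot B$ is the image of the right hand side of \eqref{eq:xi} under
$(\pi\ot\id)\oplus(\id\ot\pi)$. Therefore $J'\in B\ot B$.

By \eqref{eq:xi}--\eqref{eq:bracket}, $J\varDelta(\xi')J^{-1}$ is the
commutator of $z\ot1+1\ot z-J'J^{-1}$ and $\xi\ot1+1\ot\xi$. Using
\eqref{eq:commute} we obtain
\[ (\xi'\ot1+1\ot\xi')J-J\varDelta(\xi')\in\widetilde B\ot\widetilde B. \]
Write $\xi'=\sum u_ks^k$. Let $k<n$, and assume that
$u_0,\dots,u_{k-1}\in\widetilde B$. The coefficient of $s^k$ in the last
formula shows that $du_k\in\widetilde B\ot\widetilde B$, that is,
$u_k\in\widetilde P$. By \eqref{eq:bracket},
$u_k\in\widetilde B^+\widetilde P\widetilde B+\widetilde B\widetilde
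P\widetilde B^+$. Thus $u_k\in\widetilde B$ by Thm.~\ref{th:key} for
$V\oplus Y$. This completes the induction.
\end{proof}

By \eqref{eq:ode}, the coefficient of $s^k$ in $J$ is $f_k(\eta^{\ot k})$ for a
graded morphism $f_k:Y^{\ot k}\to T\ot T$, and $f_1=d\rho$. It has degree at
least $2k$, so we may put $s=1$:
\begin{equation}\label{eq:Jeta}
J(\eta)=1+d\rho(\eta)+\sum_{k\ge2}f_k(\eta^{\ot k}).
\end{equation}
If $V$ has an additional grading by an abelian group, we always choose $\rho$,
and hence the $f_k$, compatible with it.

\begin{theor}\label{th:twists}
\begin{enumerate}
\item $J(\eta)$ is a twist of $B$ for every $\eta\in Y^\natural$.
\item For every twist $J$ there are $u$ and $\eta$ with $J^u=J(\eta)$. If
$V^\natural=0$, then $u$ and $\eta$ are unique.
\item Assume that $V$ is graded by an abelian group, and let $\Sigma$ be a
subsemigroup of this group. If $\eta$ has degrees in $\Sigma$, then so has
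$J(\eta)-1$. If $J-1$ has degrees in $\Sigma$, then $\eta$ in (2) can be chosen
with degrees in $\Sigma$.
\end{enumerate}
\end{theor}

\begin{proof}
(1) For $J=(\gamma\ot\gamma)\varDelta(\gamma)^{-1}$, both sides of the twist
equation equal
$(\gamma\ot\gamma\ot\gamma)\,(\varDelta\ot\id)\varDelta(\gamma)^{-1}$. Now use
Prop.~\ref{pr:ode} and $\varepsilon(\gamma)=1$.

(2) By \eqref{eq:Jeta}, the component $J(\eta)_n$ is the sum of
$d\rho(\eta_n)$ and of a function of the $\eta_m$ with $m<n$. Assume that $J$
and $J(\eta)$ agree in degrees $<n$. Then $J_n-J(\eta)_n$ satisfies
\eqref{eq:cocycle}. By \eqref{eq:H2} it equals $d\rho(y)+db$ with
$y\in Y_n^\natural$ and $b\in B_n^\natural$. Hence $J^{1-b}$ and $J(\eta+y)$
agree in degrees $\le n$, and existence follows by induction.

Assume that $V^\natural=0$ and $J(\eta)^u=J(\eta')$, and that $u-1$ and
$\eta'-\eta$ vanish in degrees $<n$. Then $du_n=d\rho(\eta'_n-\eta_n)$. So
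$\eta'_n=\eta_n$ by \eqref{eq:H2}, and $u_n\in V^\natural=0$. This proves
uniqueness.

(3) The first claim follows from \eqref{eq:Jeta}. For the second, choose $y$
and $b$ with degrees in $\Sigma$ in each step of the proof of (2).
\end{proof}

For a Hopf algebra $Q$ in $\cV$ with product $m$, a \textit{Hopf $2$-cocycle}
is a normalized form $\sigma$ on $Q\ot Q$ with
\begin{equation}\label{eq:sigma}
(\sigma\ot\varepsilon)*\sigma(m\ot\id)=(\varepsilon\ot\sigma)*\sigma(\id\ot m),
\end{equation}
where $*$ is the convolution on the braided tensor product coalgebra
$Q^{\ot3}$. For $Q=\NA(V)$, the graded dual is $\NA(V^*)$, and transposition
turns \eqref{eq:sigma} into the equation for the inverse of a twist. With
$X^\natural=X^\Gamma$ we obtain

\begin{corol}\label{co:cocycles}
Assume that $V^\Gamma=0$. Then the $\Gamma$-invariant Hopf $2$-cocycles of
$\NA(V)$, up to $\Gamma$-invariant gauge transformations, are in bijection with
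$\Hom_\Gamma(\Rel(V),\CC)$.\qed
\end{corol}

\section{Comodule algebras}\label{se:comod}

Let $\cC$ be a finite tensor category and $A$ an algebra in $\cC$. We write
$\cC_A$, ${}_A\cC$ and ${}_A\cC_A$ for the categories of right modules, left
modules and bimodules. Two algebras are \textit{Morita equivalent} if their
categories of right modules are equivalent as $\cC$-module categories. We call
$A$ \textit{simple} if it has exactly two ideals in $\cC$, and \textit{minimal}
if it is a simple object of $\cC_A$. We need the following facts.

\begin{itemize}
\item[(F1)] \cite{EO} An indecomposable exact module category is equivalent to
$\cC_A$, where $A=\iEnd(X)$ is the internal endomorphism algebra of any
non-zero object $X$. If $X$ is simple, then $A$ is minimal.
\item[(F2)] \cite{EO,Sch2} Let $\cC_S$ be indecomposable and exact. The tensor
category ${}_S\cC_S$ is then called \textit{Morita equivalent} to $\cC$. Every
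algebra in ${}_S\cC_S$ is an algebra in $\cC$, and this induces a bijection
between the indecomposable exact module categories over ${}_S\cC_S$ and over
$\cC$. The functor $X\mapsto X\ot S$ is a braided equivalence of the centres
$\cZ(\cC)\to\cZ({}_S\cC_S)$.
\item[(F3)] \cite{Sk,AM} Let $\cC=\Rep U$ for a Hopf algebra $U$, and let $A$
be simple. Then $\cC_A$ is indecomposable and exact. For $X\in\cC_A$ some
$X^{\oplus n}$, $n\ge1$, is a free $A$-module, and hence
$\dim\iEnd(X)\cdot\dim A=(\dim X)^2$.
\end{itemize}

Let $\cD$ be a fusion category with a braided equivalence $\cV\simeq\cZ(\cD)$.
We view the objects of $\cV$ as objects of $\cD$ with a half-braiding. Let $Q$
be a finite-dimensional Hopf algebra in $\cV$. The right $Q$-comodules in $\cD$
form a tensor category $\cD^Q$, which is also the category of left modules over
the dual Hopf algebra $Q^*$. We denote coactions by $\delta$ and coinvariants
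by $X^\co$. By the structure theorem for Hopf modules, cf.~\cite{Sch1},
$X\simeq X^\co\ot Q$ for $X\in(\cD^Q)_Q$, and $X\mapsto X^\co$ is a tensor
equivalence
\begin{equation}\label{eq:hopfmod}
{}_Q(\cD^Q)_Q\simeq{}_Q\cD.
\end{equation}

For the rest of this section let $Q=\NA(V)$. An algebra in $\cD^Q$ is called
\textit{cleft} if it is isomorphic to $Q$ as a comodule.

\begin{propo}\label{pr:cleft}
Assume that $\Hom_\cD(V,\one)=0$. There is a bijection $\eta\mapsto A(\eta)$
from $\Hom_\cD(\Rel(V),\one)$ to the set of isomorphism classes of cleft
algebras in $\cD^Q$. These algebras have no non-trivial automorphisms.
\end{propo}

\begin{proof}
Composition with $\varepsilon$ identifies the comodule maps $X\to Q$ with the
morphisms $X\to\one$ in $\cD$. Hence a colinear product on $Q$ with unit $1$
has the form $m_\sigma=(\sigma\ot m)\varDelta_{Q\ot Q}$ for a unique normalized
$\sigma\in\Hom_\cD(Q\ot Q,\one)$. It is associative if and only if
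$\sigma(m_\sigma\ot\id)=\sigma(\id\ot m_\sigma)$. This is
Eq.~\eqref{eq:sigma}, because the half-braiding of $Q$ is natural with respect
to $\sigma$. In the same way, the comodule automorphisms of $Q$ which fix $1$
correspond to the normalized elements of $\Hom_\cD(Q,\one)$, and they act on
$\sigma$ by gauge transformations.

By naturality of half-braidings, $X^\natural=\Hom_\cD(\one,X)$ is a coefficient
functor. Now apply Thm.~\ref{th:twists} to $Q^*=\NA(V^*)$, and let $A(\eta)$ be
given by the transpose of $J(\eta)^{-1}$.
\end{proof}

The next observation is essentially contained in \cite{GM}.

\begin{lemma}\label{le:conj}
Assume that all simple objects of $\cD$ are invertible, and let $A$ be a
minimal algebra in $\cD^Q$. The simple right $A$-modules are the $c\ot A$ with
$c\in\cD$ simple. The minimal algebras which are Morita equivalent to $A$ are
the conjugates $c\ot A\ot c^{-1}$.
\end{lemma}

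\begin{proof}
A non-zero module $X$ has $X^\co\ne0$, and so it receives a non-zero map from
one of the simple modules $c\ot A$. An equivalence of module categories
preserves simple objects and their internal endomorphism algebras, and
$\iEnd(c\ot A)=c\ot A\ot c^{-1}$.
\end{proof}

Cleft algebras are minimal, since each non-zero subcomodule contains $1$.

\section{Filtrations of comodule algebras}\label{se:filt}

From now on $\Gamma$ is abelian, $\dim\NA(V)<\infty$, and we use the notation
of the introduction. For $w\in\Wg$, the module $V_w$ has a basis of elements
$x_\beta$, $\beta=w(\alpha_1),\dots,w(\alpha_\theta)$. Here $x_\beta$ has
degree $\beta$ and spans a Yetter-Drinfeld module of class $\bar\beta$. Put
\[ Q_w=\NA(V_w),\qquad \cD=\Rep\Gamma,\qquad
\cC_w=\cD^{Q_w}=\Rep(Q_w^*\#\CC\Gamma). \]
We omit the index if $w=\id$. The component of $Q_w$ of degree $\beta$ is
isotypic of class $\bar\beta$. All gradings are viewed as gradings by $\RR$.

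Let $\Delta_+$ be the set of positive roots of $V$, and $\Delta_+^w$ that of
$V_w$, both as subsets of $\ZZ^\theta$. For a root $\beta$ let $N_\beta>1$ be
the order of $\mathbf q(\bar\beta)$, and let
$h_\beta=1+t^\beta+\dots+t^{(N_\beta-1)\beta}$. By \cite{H1,HS1}, the Hilbert
series of $Q_w$ is $\prod_{\beta\in\Delta_+^w}h_\beta$. If
$w=s_{i_1}\cdots s_{i_m}$ is reduced and
$\beta_k=s_{i_1}\cdots s_{i_{k-1}}(\alpha_{i_k})$, then the $\beta_k$ are
distinct elements of $\Delta_+$, and
\begin{equation}\label{eq:roots}
\Delta_+^w=\big(\Delta_+\setminus\{\beta_1,\dots,\beta_m\}\big)
\cup\{-\beta_1,\dots,-\beta_m\}.
\end{equation}

\begin{theor}\cite[Thm.~6.15, Lemma~6.11]{HS1}\label{th:HS}
For each $w\in\Wg$ there is a unique $\NN_0^\theta$-graded right coideal
subalgebra $E^w\subset Q$ with Hilbert series
$\prod_{\beta\in\Delta_+\cap\Delta_+^w}h_\beta$. The $E^w$ are pairwise
distinct, and there are no other $\NN_0^\theta$-graded right coideal
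subalgebras.
\end{theor}

In the notation of \cite{HS1}, $E^w=E(ww_0)$ for a longest morphism $w_0$.

Next we recall the semisimple case, see \cite{EGNO} and \cite[Sect.~10]{ENO}. A
\textit{twisted group algebra} in $\cD$ is an algebra
$R=\bigoplus_{\chi\in F}\CC e_\chi$, where $F\subset\widehat\Gamma$ is a
subgroup and $e_\chi$ is invertible of weight $\chi$. Its isomorphism class is
determined by the Lagrangian subgroup
\[ L=\{(g,\chi)\mid\chi\in F,\ e_\chi r=(g\cdot r)e_\chi
\text{ for all }r\in R\}, \]
and every Lagrangian subgroup occurs. We write $R=R_L$ and
$\cD_L={}_R\cD_R$. The simple objects of $\cD_L$ are invertible and form the
group $\Lambda/L$, and the functor $\cV\simeq\cZ(\cD_L)\to\cD_L$ induces the
quotient map. Thus an object of $\cV$ of class $\lambda\in L$ is isomorphic to
$\one$ in $\cD_L$. Its half-braiding with $c\in\Lambda/L$ is then a scalar, and
this pairing identifies $\Lambda/L$ with $\widehat L$.

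An algebra $A$ in $\cC_w$ is minimal if and only if $A^\co$ is a twisted group
algebra. Indeed, the part of weight $\chi$ of $A^\co$ is $\Hom_A(\chi\ot A,A)$,
so one implication is Schur's lemma. The other holds because each non-zero
right ideal in $\cC_w$ contains a coinvariant weight vector.

We have ${}_R(\cC_w)_R=\cD_L^{Q_w}$ for $R=R_L$. Moreover
$\Hom_{\cD_L}(V_w,\one)=0$, since $\mathbf q(\bar\beta)\ne1$ for all roots
$\beta$. So Prop.~\ref{pr:cleft} attaches a cleft algebra in $\cD_L^{Q_w}$ to
each element of
\[ \Hom_{\cD_L}(\Rel(V_w),\one)\simeq
\bigoplus_{\bar\beta\in L}\big(\Rel(V_w)_\beta\big)^*\supset\Par(w,L). \]
We denote it by $A(w,L,\eta)$. It is a minimal algebra in $\cC_w$ with
underlying comodule $R_L\ot Q_w$. For $\eta=0$ it is the algebra $R_L\ot Q_w$
with product $(r\ot x)(r'\ot x')=r(x_{(-1)}\cdot r')\ot x_{(0)}x'$.

\begin{lemma}\label{le:orbits}
$A(w,L,\eta)$ and $A(w,L,\eta')$ are Morita equivalent if and only if
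$\eta'\in\widehat L\eta$.
\end{lemma}

\begin{proof}
By (F2) we may work in $\cD_L^{Q_w}$. Let $c\in\Lambda/L$ correspond to
$\zeta\in\widehat L$. Identify $c\ot Q_w\ot c^{-1}$ with $Q_w$ by the
half-braiding. Then conjugation by $c$ multiplies the component of degree
$\beta$ of the cocycle $\sigma$ by $\zeta(\bar\beta)$. By \eqref{eq:Jeta} it
carries $A(w,L,\eta)$ to $A(w,L,\zeta\eta)$. The claim follows from
Lemma~\ref{le:conj} and Prop.~\ref{pr:cleft}.
\end{proof}

A \textit{filtration} of $X\in\cC_w$ is an increasing, right continuous family
of $\Gamma$-submodules $X_{\le a}$, $a\in\RR$, which are $0$ for $a\ll0$ and
$X$ for $a\gg0$, such that
\[ \delta(X_{\le a})\subset\sum_\beta X_{\le a-\beta}\ot(Q_w)_\beta. \]
Equivalently, $X$ is a filtered module over the graded algebra
$U=Q_w^*\#\CC\Gamma$. Then $\gr X$ is a graded object of $\cC_w$. For an
algebra we require in addition that $1\in A_{\le0}$ and
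$A_{\le a}A_{\le b}\subset A_{\le a+b}$.

\begin{lemma}\label{le:type}
Every minimal algebra $A$ in $\cC$ has a filtration with
$\gr A\simeq R_L\ot E^w$ for some $w$ and $L$. The algebras $R_L\ot E^w$ are
minimal and pairwise not Morita equivalent.
\end{lemma}

\begin{proof}
Let $R_L=A^\co$. All degrees of $Q^+$ are positive. So
\begin{equation}\label{eq:canonical}
A_{\le a}=\{x\in A\mid\delta(x)\in A\ot Q_{\le a}\}
\end{equation}
is a filtration with $A_{\le0}=R_L$ and $A_{<0}=0$. For $x\in A_{\le a}$, the
component of $\delta(x)$ in $A\ot Q_a$ lies in $R_L\ot Q_a$. This defines an
embedding $\gr A\to R_L\ot Q$ of graded algebras in $\cC$. Its image in degree
$\beta$ is stable under $R_L$ and $\Gamma$. As $Q_\beta$ is isotypic, it has
the form $R_L\ot E_\beta$. Then $E=\bigoplus E_\beta=\gr A\cap Q$ is a graded
right coideal subalgebra, and $E=E^w$ by Thm.~\ref{th:HS}.

The algebra $R_L\ot E^w$ has coinvariants $R_L$, and \eqref{eq:canonical} is
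its filtration by degree. Conjugation by a character of $\Gamma$ only rescales
the components of the coaction. So it changes neither $A^\co$ nor the
filtration \eqref{eq:canonical}. By Lemma~\ref{le:conj}, the Morita class
determines $R_L$ and the Hilbert series of $E^w$, and hence $L$ and $w$.
\end{proof}

The following lemma imitates the proof that maximal orders are Morita
equivalent.

\begin{lemma}\label{le:limit}
Let $A_1,A_2$ be Morita equivalent filtered algebras in $\cC_w$. If $\gr A_1$
and $\gr A_2$ are simple, then they are Morita equivalent.
\end{lemma}

\begin{proof}
The algebras $A_1$ and $A_2$ are simple as well. Write $A_1=\iEnd(X)$ for a
right $A_2$-module $X$. Then $(\dim X)^2=\dim A_1\dim A_2$ by (F3). Filter the
object $X$ by the subspaces $U_{\le a}X$, and then give $X$ the quotient
filtration of $A_1\ot X\ot A_2$. This makes $X$ a filtered bimodule. We obtain
a morphism of algebras
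\[ \gr A_1\to\iEnd(\gr X), \]
where $\gr X$ is viewed as a right $\gr A_2$-module. It is injective, since
$\gr A_1$ is simple, and both sides have the same dimension by (F3). Now
use (F1).
\end{proof}

\begin{lemma}\label{le:positive}
An algebra $A$ in $\cC_w$ has a filtration with $\gr A\simeq R_L\ot Q_w$ as
graded algebras if and only if $A\simeq A(w,L,\eta)$ for some
$\eta\in\Par(w,L)$.
\end{lemma}

\begin{proof}
Let $R=R_L$. In the product $m_\sigma$, the component of $\sigma$ of degree
$\beta$ lowers degrees by $\beta$. If $\eta\in\Par(w,L)$, then by
Thm.~\ref{th:twists}(3) the form $\sigma-\varepsilon\ot\varepsilon$ has only
positive degrees. So the filtration of $R\ot Q_w$ by degree has the required
property.

Conversely, let $\gr A\simeq R\ot Q_w$. The comodule $A$ embeds in
$A^\co\ot Q_w$, whence $\dim A^\co\ge\dim R$. On the other hand
$\gr(A^\co)\subset(\gr A)^\co=R$. So equality holds. Thus
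$A^\co\subset A_{\le0}$, $A^\co\cap A_{<0}=0$, and $A^\co\simeq R$ as an
algebra. In particular $A$ is a filtered algebra in $\cD_L^{Q_w}$. Choose a
retraction $p:A\to R$ in the semisimple category $\cD_L$ with $p(A_{<0})=0$.
The comodule map
\[ (p\ot\id)\delta:A\to R\ot Q_w \]
is injective, since it is injective on coinvariants, and it preserves the
filtrations. By counting dimensions it is an isomorphism of filtered objects.
Hence $A$ is cleft. Its cocycle is the product of $A$ followed by $p$, and so
it vanishes in negative degrees. The only component of $Q_w\ot Q_w$ of degree
$0$ is $\CC1$. Thus Thm.~\ref{th:twists}(3) applies to the semigroup of
positive degrees, and $A\simeq A(w,L,\eta)$ with $\eta\in\Par(w,L)$.
\end{proof}

\section{Reflections of comodule algebras}\label{se:refl}

We extend the bijections of \cite[Thm.~5.6]{HS1} from graded coideal
subalgebras to all algebras. The underlying construction is the partial
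dualization of \cite{AHS,HS2,BLS}.

\begin{propo}\label{pr:Theta}
Let $w\in\Wg$, $w'=ws_i$ and $\beta=w(\alpha_i)$. There is an exact lax
monoidal functor $\Theta:\cC_w\to\cC_{w'}$ with the following properties.
\begin{enumerate}
\item $\Theta$ comes from a Morita equivalence as in \textup{(F2)}. It
preserves simple algebras and induces a bijection between their Morita classes.
\item $\Theta$ extends to graded and to filtered objects and algebras, commutes
with $\gr$, and multiplies Hilbert series by $h_{-\beta}$.
\item Let $A$ be an algebra in which every $a$ with
$\delta(a)\in A\ot\CC[x_\beta]$ is coinvariant. Then
$\Theta(A)^\co\simeq A^\co$ as algebras in $\cD$.
\end{enumerate}
\end{propo}

\begin{proof}
Let $S=\CC[x_{-\beta}]\subset Q_{w'}$. This is a Hopf subalgebra, and a minimal
algebra in $\cC_{w'}$. We show that ${}_S(\cC_{w'})_S\simeq\cC_w$.

The projection $Q_{w'}^*\to S^*$ gives a decomposition $Q_{w'}^*=K\#S^*$. Here
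$K$ is a Hopf algebra in $\cZ(\cD^S)$, the category of Yetter-Drinfeld modules
over $S^*\#\CC\Gamma$, and $\cC_{w'}$ is the category of $K$-modules in
$\cD^S$. By \cite[Sect.~3]{AHS} and \cite[Sect.~8]{HS2}, $K$ is the Nichols
algebra of a direct sum of simple objects $X_j$, $j\ne i$. The object $X_j$ has
one-dimensional components in the degrees
\[ -w(\alpha_j),\quad -w(\alpha_j)-\beta,\quad\dots,\quad -w'(\alpha_j). \]

By (F2) and \eqref{eq:hopfmod}, $X\mapsto(X\ot S)^\co$ is a braided equivalence
$\cZ(\cD^S)\to\cZ({}_S\cD)$. It preserves the underlying graded objects in
$\cV$, by means of $\id\ot\varepsilon$. Let $K'$ and $X_j'$ be the images of
$K$ and $X_j$. An $S$-bimodule in the category of $K$-modules is the same as a
$K\ot S$-module in the category of $S$-bimodules. Hence
\[ {}_S(\cC_{w'})_S\simeq{}_{K'}({}_S\cD)={}_{K'\#S}\cD \]
as tensor categories.

A homogeneous $S$-coinvariant element of $X_j'$ generates a subobject under the
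action of $S$. As $X_j'$ is simple and $x_{-\beta}$ has degree $-\beta$, the
coinvariants of $X_j'$ form its component of degree $-w(\alpha_j)$, and they
generate $X_j'$. Since $K'$ is the Nichols algebra of $\bigoplus X_j'$, these
components and $x_{-\beta}$ are primitive in $K'\#S$ and generate it. A
primitive element with zero projection to $S$ is a coinvariant primitive
element of $K'$, so there are no further primitive elements. Therefore
$K'\#S\simeq\NA(V_w^*)=Q_w^*$, which proves the claim.

Let $\Theta$ be the composite $\cC_w\simeq{}_S(\cC_{w'})_S\to\cC_{w'}$. Every
ideal of $\Theta(A)$ is an $S$-bimodule. So (1) follows from (F1)--(F3).

All constructions respect the gradings, and $\Theta(X)\simeq X\ot S$ as a
graded space. Being exact, $\Theta$ is the tensor product over
$U=Q_w^*\#\CC\Gamma$ with the graded bimodule $\Theta(U)$, which is projective
over $U$. Its lax monoidal structure is induced by the graded map
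$\Theta(U)\ot\Theta(U)\to\Theta(U\ot U)$. This implies (2).

For $\chi\in\widehat\Gamma$ we have $\Hom(\chi,\Theta(A))=\Hom(Z_\chi,A)$,
where $Z_\chi\in\cC_w$ corresponds to the free bimodule $S\ot\chi\ot S$. The
algebra $K'$ acts trivially on $Z_\chi$, that is, $Z_\chi$ is a comodule over
$\CC[x_\beta]$. Under the assumption of (3), every morphism $Z_\chi\to A$ has
its image in $A^\co$. Hence
$\Theta(A)^\co=\Theta(A^\co)^\co=(A^\co\ot S)^\co=A^\co$.
\end{proof}

For each $w\in\Wg$ fix a reduced expression, and let $\Theta_w:\cC\to\cC_w$ be
the composite of the corresponding functors $\Theta$.

\begin{lemma}\label{le:full}
$\Theta_w(R_L\ot E^w)\simeq R_L\ot Q_w$ as graded algebras in $\cC_w$.
\end{lemma}

\begin{proof}
Use the notation of \eqref{eq:roots}, and let $w_k=s_{i_1}\cdots s_{i_k}$. Let
$A_k\in\cC_{w_k}$ be the image of $A_0=R_L\ot E^w$ under the first $k$
functors. By Prop.~\ref{pr:Theta}(2), its Hilbert series is
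\[ \dim R_L\prod_{\beta\in\Psi_k}h_\beta,\qquad
\Psi_k=(\Delta_+\cap\Delta_+^w)\cup\{-\beta_1,\dots,-\beta_k\}
\subset\Delta_+^{w_k}. \]
We prove by induction that $A_k^\co=R_L$, and that this is the part of degree
$0$. Assume this for some $k$. The projection $p:A_k\to R_L$ is an algebra map,
since all degrees lie in the cone spanned by $\Delta_+^{w_k}$. Thus
$(p\ot\id)\delta$ embeds $A_k$ into $R_L\ot Q_{w_k}$ as a graded algebra.

If $k<m$, then $\beta_{k+1}$ is a simple root of $\Delta_+^{w_k}$ which does
not belong to $\Psi_k$. So $A_k$ vanishes in the degrees $n\beta_{k+1}$,
$n\ge1$, and $A_k\cap(R_L\ot\CC[x_{\beta_{k+1}}])=R_L$. Now
Prop.~\ref{pr:Theta}(3) gives the claim for $k+1$. For $k=m$ we have
$\Psi_m=\Delta_+^w$, and the embedding is bijective.
\end{proof}

\section{Classification of module categories}

Let $H$ be a finite-dimensional pointed Hopf algebra with abelian group
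$\Gamma$ and infinitesimal braiding $V$. By \cite{A1} and \cite{AG}, $H$ is a
cocycle deformation of $Q\#\CC\Gamma$, where $Q=\NA(V)$. So $\Rep H$ is Morita
equivalent to $\Rep(Q\#\CC\Gamma)={}_Q\cD$, and hence to $\cC$ by
\eqref{eq:hopfmod}. We fix such an equivalence, and identify the module
categories over $\Rep H$ and over $\cC$ by (F2).

For $\eta\in\Par(w,L)$, let $\cM(w,L,\eta)$ be the module category $\cC_A$,
where $A$ is a simple algebra such that $\Theta_w(A)$ is Morita equivalent to
$A(w,L,\eta)$. It is well defined by Prop.~\ref{pr:Theta}(1), and it is
indecomposable and exact by (F3).

\begin{theor}\label{th:main}
Every indecomposable exact module category over $\Rep H$ is equivalent to
$\cM(w,L,\eta)$ for some $w\in\Wg$, some Lagrangian subgroup $L\subset\Lambda$
and some $\eta\in\Par(w,L)$. Moreover,
$\cM(w,L,\eta)\simeq\cM(w',L',\eta')$ if and only if $w=w'$, $L=L'$ and
$\eta'\in\widehat L\eta$.
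\end{theor}

\begin{proof}
By (F1), the given category is $\cC_A$ for a minimal algebra $A$. By
Lemma~\ref{le:type}, $A$ has a filtration with $\gr A\simeq R_L\ot E^w$. Then
\[ \gr\Theta_w(A)\simeq\Theta_w(R_L\ot E^w)\simeq R_L\ot Q_w \]
by Prop.~\ref{pr:Theta}(2) and Lemma~\ref{le:full}. Lemma~\ref{le:positive}
shows that $\Theta_w(A)\simeq A(w,L,\eta)$ with $\eta\in\Par(w,L)$. Thus
$\cC_A\simeq\cM(w,L,\eta)$.

Assume that also $\cC_A\simeq\cM(w',L',\eta')$. Then $\Theta_{w'}(A)$ is Morita
equivalent to $A(w',L',\eta')$. Both algebras are filtered. By
Prop.~\ref{pr:Theta}(2) and Lemmas~\ref{le:positive} and \ref{le:full}, their
associated graded algebras are
\[ \Theta_{w'}(R_L\ot E^w)\qquad\text{and}\qquad
R_{L'}\ot Q_{w'}\simeq\Theta_{w'}(R_{L'}\ot E^{w'}). \]
These are simple, and hence Morita equivalent by Lemma~\ref{le:limit}. By
Prop.~\ref{pr:Theta}(1), so are $R_L\ot E^w$ and $R_{L'}\ot E^{w'}$. Therefore
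$w=w'$ and $L=L'$ by Lemma~\ref{le:type}. The rest is Lemma~\ref{le:orbits}.
\end{proof}

\begin{remar}
Here are three examples. In each of them $\bar\beta=0$ for the degrees of all
relations, so that $\Par(w,L)$ does not depend on $L$, and $\widehat L$ acts
trivially.

(i) For the Taft algebra of dimension $n^2$, the Lagrangian subgroups
correspond to the divisors of $n$. There are two morphisms $w$, and $\Rel(V_w)$
is one-dimensional of degree $\pm n\alpha_1$. We get a line and a point for
each divisor, in agreement with \cite{EO}.

(ii) Let $|\Gamma|=2$ and let $\NA(V)$ be an exterior algebra. There are two
Lagrangian subgroups. The morphisms are given by signs,
$w(\alpha_j)=\epsilon_j\alpha_j$, and the relations have the degrees
$\epsilon_j\alpha_j+\epsilon_k\alpha_k$, $j\le k$. If
$\alpha_1<\dots<\alpha_\theta$, then $\dim\Par(w,L)$ is the sum of all $k$ with
$\epsilon_k=1$. These are the dimensions of the Schubert cells of the
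Lagrangian Grassmannian of $V\oplus V^*$. This agrees with the description by
subspaces with a symmetric form in \cite{EO}.

(iii) Let $|\Gamma|=3$, and let $V$ be the sum of two copies of a module of
class $(g,\chi)$ with $\chi(g)\ne1$. This is of Cartan type $A_2$. With
$a=w(\alpha_1)$ and $b=w(\alpha_2)$, the relations of $Q_w$ have the degrees
$3a$, $3b$, $3a+3b$, $2a+b$ and $a+2b$. For each of the two Lagrangian
subgroups we get six affine spaces, of dimensions $0,1,\dots,5$.
\end{remar}

\section{Morita equivalence of pointed Hopf algebras}

Let $H$ and $H'$ be finite-dimensional pointed Hopf algebras with abelian
groups $\Gamma$, $\Gamma'$ and infinitesimal braidings $V$, $V'$. An
\textit{isometry} $\Lambda\to\Lambda'$ is a group isomorphism which preserves
$\mathbf q$. It \textit{carries $V_w$ to $V'$} if it matches the classes of
their simple summands, with multiplicities.

\begin{theor}\label{th:morita}
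The following are equivalent.
\begin{enumerate}
\item The categories of finite-dimensional Yetter-Drinfeld modules over $H$ and
$H'$ are equivalent as braided tensor categories.
\item $\Rep H$ and $\Rep H'$ are Morita equivalent.
\item For some $w\in\Wg$ there is an isometry $\Lambda\to\Lambda'$ which
carries $V_w$ to $V'$.
\end{enumerate}
\end{theor}

\begin{proof}
The equivalence of (1) and (2) is \cite[Thm.~8.12.3]{EGNO}. We may assume that
$H'=\NA(V')\#\CC\Gamma'$. Let $\cD'=\Rep\Gamma'$.

Assume (3). The isometry lifts to a braided equivalence $\cV\to\cZ(\cD')$. By
\cite{ENO}, it is induced by a tensor equivalence $\cD_L\simeq\cD'$ for some
$L$. Then $\cD_L^{Q_w}\simeq\cD'^{\NA(V')}$. The left hand side is Morita
equivalent to $\Rep H$ by Prop.~\ref{pr:Theta}, and the right hand side to
$\Rep H'$ by \eqref{eq:hopfmod}. This proves (2).

Assume (1) and (2). There are $|\Gamma|^2$ simple Yetter-Drinfeld modules over
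$\NA(V)\#\CC\Gamma$, see \cite{RS}. Hence $|\Gamma|=|\Gamma'|$. By
Thm.~\ref{th:main} there are $w$, $L$ and $\eta$ such that $\Rep H'$ is
equivalent to the category $\cE$ of bimodules over $A=A(w,L,\eta)$ in
$\cD_L^{Q_w}$.

An invertible bimodule is simple as a right module. By Lemma~\ref{le:conj} it
is given by an element $c\in\Lambda/L$ and an isomorphism
$A\simeq c\ot A\ot c^{-1}$. By Prop.~\ref{pr:cleft} and the proof of
Lemma~\ref{le:orbits}, such an isomorphism is unique, and it exists only if $c$
fixes $\eta$. But $\cE$ has $|\Gamma'|=|\widehat L|$ invertible objects. So
$\widehat L$ fixes $\eta$. Thus $\eta$, and by Thm.~\ref{th:twists}(3) also the
cocycle $\sigma$ of $A$, has only degrees $\beta$ with $\bar\beta=0$. In other
words, $\sigma$ is a morphism in $\cV$.

Let $S$ be the deformation of the Hopf algebra $Q_w$ in $\cV$ by $\sigma$. It
is generated by $V_w$, and it has the same coalgebra as $Q_w$. The tensor
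equivalence $\cD_L^S\simeq\cD_L^{Q_w}$ defined by $\sigma$ sends the algebra
$S$ to $A$. So $\cE\simeq{}_S(\cD_L)$ by \eqref{eq:hopfmod}. This category has
only $|\Gamma|$ simple objects. They must be those of $\cD_L$, with trivial
action, and therefore the augmentation ideal $\mathfrak m$ of $S$ is nilpotent.
The graded Hopf algebra $\bigoplus_n\mathfrak m^n/\mathfrak m^{n+1}$ has
dimension $\dim Q_w$ and is generated by the quotient
$\mathfrak m/\mathfrak m^2$ of $V_w$. It is a Nichols algebra by
\cite[Thm.~4.13]{A1}. Comparing dimensions we get
$\mathfrak m/\mathfrak m^2=V_w$.

Finally, $\cD_L$ is the subcategory of semisimple objects of $\cE$, and
\[ \mathrm{Ext}^1_\cE(c,c')=\Hom_{\cD_L}(\mathfrak m/\mathfrak m^2\ot c,c')
\qquad\text{for }c,c'\in\cD_L. \]
Tensoring extensions on the left with objects of $\cD_L$ recovers the
half-braiding of $\mathfrak m/\mathfrak m^2$. So the tensor category $\cE$
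determines $\cD_L$ and $V_w\in\cZ(\cD_L)$. In the same way $\Rep H'$ determines
$\cD'$ and $V'\in\cZ(\cD')$. We obtain a braided equivalence
$\cV\to\cZ(\cD')$ which sends $V_w$ to $V'$. On simple objects it is the
required isometry.
\end{proof}

\begin{thebibliography}{AAGMV}

\bibitem[AAGMV]{AAGMV} N.~Andruskiewitsch, I.~Angiono, A.~Garc\'ia Iglesias,
A.~Masuoka, and C.~Vay, \emph{Lifting via cocycle deformation}, J. Pure Appl.
Algebra \textbf{218} (2014), 684--703.

\bibitem[AHS]{AHS} N.~Andruskiewitsch, I.~Heckenberger, and H.-J. Schneider,
\emph{The Nichols algebra of a semisimple Yetter-Drinfeld module}, Amer. J.
Math. \textbf{132} (2010), 1493--1547.

\bibitem[AM]{AM} N.~Andruskiewitsch and J.~M. Mombelli, \emph{On module
categories over finite-dimensional Hopf algebras}, J. Algebra \textbf{314}
(2007), 383--418.

\bibitem[A1]{A1} I.~Angiono, \emph{On Nichols algebras of diagonal type},
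J. Reine Angew. Math. \textbf{683} (2013), 189--251.

\bibitem[A2]{A2} I.~Angiono, \emph{Pointed Hopf algebras revisited, with a view
from tensor categories}, arXiv:2510.03124.

\bibitem[AG]{AG} I.~Angiono and A.~Garc\'ia Iglesias, \emph{Liftings of Nichols
algebras of diagonal type II: all liftings are cocycle deformations}, Selecta
Math. \textbf{25} (2019).

\bibitem[BLS]{BLS} A.~Barvels, S.~Lentner, and C.~Schweigert, \emph{Partially
dualized Hopf algebras have equivalent Yetter-Drinfel'd modules}, J. Algebra
\textbf{430} (2015), 303--342.

\bibitem[BB]{BB} A.~Beilinson and J.~Bernstein, \emph{A proof of Jantzen
conjectures}, Adv. Soviet Math. \textbf{16} (1993), 1--50.

\bibitem[BFS]{BFS} R.~Bezrukavnikov, M.~Finkelberg, and V.~Schechtman,
\emph{Factorizable sheaves and quantum groups}, Lecture Notes in Math. 1691,
Springer, 1998.

\bibitem[EGNO]{EGNO} P.~Etingof, S.~Gelaki, D.~Nikshych, and V.~Ostrik,
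\emph{Tensor categories}, Math. Surveys Monogr. 205, Amer. Math. Soc., 2015.

\bibitem[ENO]{ENO} P.~Etingof, D.~Nikshych, and V.~Ostrik, \emph{Fusion
categories and homotopy theory}, Quantum Topol. \textbf{1} (2010), 209--273.

\bibitem[EO]{EO} P.~Etingof and V.~Ostrik, \emph{Finite tensor categories},
Mosc. Math. J. \textbf{4} (2004), 627--654.

\bibitem[GM]{GM} A.~Garc\'ia Iglesias and M.~Mombelli, \emph{Representations of
the category of modules over pointed Hopf algebras over $\mathbb S_3$ and
$\mathbb S_4$}, arXiv:1006.1857.

\bibitem[H1]{H1} I.~Heckenberger, \emph{The Weyl groupoid of a Nichols algebra
of diagonal type}, Invent. Math. \textbf{164} (2006), 175--188.

\bibitem[H2]{H2} I.~Heckenberger, \emph{Classification of arithmetic root
systems}, Adv. Math. \textbf{220} (2009), 59--124.

\bibitem[HS1]{HS1} I.~Heckenberger and H.-J. Schneider, \emph{Right coideal
subalgebras of Nichols algebras and the Duflo order on the Weyl groupoid},
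Israel J. Math. \textbf{197} (2013), 139--187.

\bibitem[HS2]{HS2} I.~Heckenberger and H.-J. Schneider, \emph{Yetter-Drinfeld
modules over bosonizations of dually paired Hopf algebras}, Adv. Math.
\textbf{244} (2013), 354--394.

\bibitem[KS1]{KS1} M.~Kapranov and V.~Schechtman, \emph{Shuffle algebras and
perverse sheaves}, Pure Appl. Math. Q. \textbf{16} (2020), 573--657.

\bibitem[KS2]{KS2} M.~Kapranov and V.~Schechtman, \emph{PROBs and perverse
sheaves I: symmetric products}, Selecta Math. \textbf{29} (2023).

\bibitem[KaS]{KaS} M.~Kashiwara and P.~Schapira, \emph{Sheaves on manifolds},
Springer, 1990.

\bibitem[M1]{M1} M.~Mombelli, \emph{Module categories over pointed Hopf
algebras}, Math. Z. \textbf{266} (2010), 319--344.

\bibitem[M2]{M2} M.~Mombelli, \emph{Representations of tensor categories coming
from quantum linear spaces}, arXiv:0907.4517.

\bibitem[NSS]{NSS} D.~Nakamura, T.~Shibata, and K.~Shimizu, \emph{Exact module
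categories over $\mathrm{Rep}(u_q(\mathfrak{sl}_2))$}, arXiv:2503.21265.

\bibitem[N]{N} C.~Negron, \emph{Twists of quantum Borel algebras},
arXiv:1707.07802.

\bibitem[RS]{RS} D.~E. Radford and H.-J. Schneider, \emph{On the simple
representations of generalized quantum groups and quantum doubles}, J. Algebra
\textbf{319} (2008), 3689--3731.

\bibitem[Sa]{Sa} M.~Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math.
Sci. \textbf{26} (1990), 221--333.

\bibitem[Sch1]{Sch1} P.~Schauenburg, \emph{Hopf modules and Yetter-Drinfel'd
modules}, J. Algebra \textbf{169} (1994), 874--890.

\bibitem[Sch2]{Sch2} P.~Schauenburg, \emph{The monoidal center construction and
bimodules}, J. Pure Appl. Algebra \textbf{158} (2001), 325--346.

\bibitem[Sk]{Sk} S.~Skryabin, \emph{Projectivity and freeness over comodule
algebras}, Trans. Amer. Math. Soc. \textbf{359} (2007), 2597--2623.

\end{thebibliography}

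\end{document}
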